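\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\df}{def}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{On the Uncomputability of the Modulo-Sum Capacity\\ of a Two-User Multiple Access Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two senders hold independent and uniform binary messages, and the receiver of a discrete memoryless multiple access channel must recover their modulo-two sum. We show that the capacity of this problem is uncomputable: no algorithm that is given the rational transition probabilities can approximate it to within one bit. Thus it has no computable single-letter or finite-letter characterization. Moreover, no effective family of converse bounds is always tight, and the block length needed to approach capacity has no computable bound. The proof develops nearly matching lower and upper bounds for a family of channels with random states. Their capacity encodes the sofic value of a subgroup test, which is known to be inapproximable. The upper bound holds for all codes, linear or not. We also show that the exchange capacity of the two-phase two-way relay channel is uncomputable, even with a noiseless downlink and with no restriction on the relay.
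\end{abstract}

\section{Introduction}

A node in a network often has no use for the individual messages that reach it. When two users exchange data through a relay, for instance, the relay can serve both by broadcasting the exclusive-or of their messages. The basic question is how fast this sum can be conveyed over a given multiple access channel (MAC). If the receiver wants both messages, the answer is the single-letter region of Ahlswede and Liao~\cite{ahlswede,liao}. One would like a corresponding formula for the sum.

K\"orner and Marton~\cite{km} discovered that a common linear code lets a decoder recover a sum without recovering its terms. Nazer and Gastpar~\cite{ng07} formulated computation over a MAC and found the capacity when the channel is itself linear. Lattice versions for the Gaussian MAC appear in~\cite{wilson,ng11}. For general discrete channels, achievable rates based on nested linear codes are developed in~\cite{pp,lim}, and the limits of the corresponding random ensembles are studied in~\cite{sen}.

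Khisti, Hern and Narayanan~\cite{khn} ask what happens when the channel is not matched to the sum. For a three-state erasure MAC they take the better of compute-and-forward and decode-and-forward as a lower bound, and they prove an upper bound below the cut-set bound. Their bounds do not meet in general. This leads to the question of whether better schemes and better converses can eventually determine the modulo-sum capacity of every channel.

In the present paper we show that they cannot. The modulo-sum capacity of a two-user discrete memoryless MAC cannot be approximated by any algorithm, even to within one bit. The same holds for the two-phase two-way relay channel that motivates the problem. We start from the theorem of Bowen, Chapman, Lubotzky and Vidick~\cite{bclv,bcv}, which builds on $\mathsf{MIP}^*=\mathsf{RE}$~\cite{mip}, that a certain optimization over finite systems of permutations is inapproximable. We construct a channel on which every good code must repeat bits across channel uses according to such permutations. The best rate then reveals the optimum.

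Undecidability is known for network coding~\cite{li,ky}, where the network is part of the input, for channels with memory~\cite{elkouss}, and for certain entanglement-assisted problems~\cite{leditzky,bmz}. In particular, \cite{leditzky} already embeds non-local games in a MAC. These results do not cover our setting, which has two classical senders, one receiver, one fixed function of independent messages, and no memory or feedback. Our channels do have large alphabets, and we make no claim about the particular three-state channel of~\cite{khn}.

\section{Problem Statement}

A channel is specified by finite alphabets and rational transition probabilities $\Pr(z|x,y)$, and it is used memorylessly. The output alphabet is $\cZ$. In a code of length $n$ and rate $k/n$, the messages $W_1,W_2$ are independent and uniform on $\F_2^k$. The input $X^n$ is a function of $W_1$, the input $Y^n$ is a function of $W_2$, and the receiver estimates $W_1\oplus W_2$ from $Z^n$. As in~\cite{khn}, the {\em modulo-sum capacity} $C$ is the supremum of the rates achievable with vanishing average error probability. Logarithms are binary, $h$ is the binary entropy function, and $[n]=\{1,\ldots,n\}$.

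\subsection{Subgroup Tests}

Consider the free group on a finite set of generators, with identity $e$. A {\em finite action} assigns a permutation of some set $[n]$ to each generator. We write $ia$ for the image of $i$ under the word $a$, so that $i(ab)=(ia)b$. A {\em test} consists of a finite set $\cK$ of group elements and a rational payoff function $p:2^{\cK}\to[0,1]$. Its {\em sofic value} is
\begin{equation}
v=\sup\ \frac1n\sum_{i=1}^n p\big(\{a\in\cK: ia=i\}\big),
\label{eq:value}
\end{equation}
where the supremum is over all $n$ and all actions on $[n]$. A subgroup test in the sense of~\cite{bclv} takes this form after averaging over its challenges. We use the following result.

\begin{fact}[\cite{bclv,bcv}]
\label{fact}
No algorithm, given a test and a rational $\varepsilon>0$, outputs a number within $\varepsilon$ of $v$.
\end{fact}

By enlarging $\cK$, and letting $p$ ignore the new words, we assume that $\cK$ contains $e$, all generators and their inverses, and every prefix of each of its reduced words.

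\subsection{The Channel Associated with a Test}
\label{sec:channel}

Fix a test, an integer $\ell\ge4$ and a rational $\eta\in(0,1/4]$. Put $\cL=\F_2^\ell$ and $q=2^\ell$. Elements of $\cL$ are called {\em labels}, and a {\em list} is a vector $\lambda=(\lambda_a)_{a\in\cK}$ of labels. Let
\[
\cG=\{(a,b)\in\cK^2: ab\in\cK\},\qquad g=|\cG|,\qquad M=gq^2 .
\]
An {\em address} is an element of $\cG\times\cL^2$, and a {\em table} holds one bit for each address. We identify the addresses with $1,\ldots,M$ in any fixed way and put
\[
t_r=r\tau,\qquad \tau=\frac1{24(g+1)M}.
\]
For each $(a,b)\in\cG$, a list selects two addresses,
\begin{equation}
\phi_{a,b}(\lambda)=(a,b,\lambda_e,\lambda_b),\qquad
\psi_{a,b}(\lambda)=(a,b,\lambda_a,\lambda_{ab}).
\end{equation}
Let $\Phi(\lambda)$ and $\Psi(\lambda)$ be the sets of the $g$ addresses of the first and the second kind. Define $\bar p(\lambda)=p(\{a\in\cK:\lambda_a=\lambda_e\})$ and
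\begin{equation}
c(\lambda)=\frac14-\sum_{r\in\Phi(\lambda)}\Big(t_r-\frac{\eta t_r^2}{2}\Big)
-\eta\sum_{r\in\Psi(\lambda)}\Big(t_r-\frac{t_r^2}{2}\Big)-\eta^2\bar p(\lambda).
\label{eq:cost}
\end{equation}
Since $gM\tau\le1/24$, we have $0\le c(\lambda)\le1/4$. Finally let $m=\ell|\cK|+2M+q^{|\cK|}$.

The channel inputs are
\[
X=(O,P,Q,F),\qquad Y=(L,P',Q',F'),
\]
where $O$ is a label, $L$ is a list, $P,Q,P',Q'$ are tables, and $F,F'\in\F_2^m$. The output is $Z=(D,\hat F,S)$. Its noiseless part is $D=(O,L_e,T)$, where
\begin{equation}
T_r=\begin{cases}
P_r\oplus P'_r, & r\notin\Phi(L),\\
Q_{\psi_{a,b}(L)}\oplus Q'_{\psi_{a,b}(L)}, & r=\phi_{a,b}(L).
\end{cases}
\end{equation}
Thus the list causes $g$ bits of $P\oplus P'$ to be withheld, and $g$ bits of $Q\oplus Q'$ to be delivered in their place. The noisy part is
\begin{equation}
\hat F=F\oplus F'\oplus SV ,
\end{equation}
where $SV$ is the coordinatewise product of a state $S\in\F_2^m$ and an interference vector $V\in\F_2^m$. The bits of $S$ are independent, and a coordinate is {\em active} when its state bit is $1$. The coordinates of $V$ are as follows.
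\begin{center}
\begin{tabular}{lll}
\hline
Index & Interference bit & Probability of being active\\
\hline
each bit of the list & that bit of $L$ & $1/2$\\
each address $r$ & $P_r\,\one[r\in\Phi(L)]$ & $t_r$\\
each address $r$ & $Q_r\,\one[r\in\Psi(L)]$ & $\eta t_r$\\
each list $\lambda$ & $\nu\,\one[L=\lambda]$ & $c(\lambda)$\\
\hline
\end{tabular}
\end{center}
Here $\nu$ is a fair noise bit, independent of $S$, which is not revealed. The channel randomness $(S,\nu)$ is drawn afresh in each use, independently of the inputs. All transition probabilities are rational and can be computed from the test, $\ell$ and $\eta$.

\section{Main Results}

We first bound the capacity of the channel in Section~\ref{sec:channel}, and then state the consequences for general channels. Throughout,
\[
R_0=\ell+M+m-\tfrac14 .
\]

\subsection{Lower Bound}

\begin{prop}
\label{prop:lb}
The channel associated with a test of sofic value $v$ satisfies
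\begin{equation}
C\ge R_0+\eta^2\Big(v-\frac{|\cK|}{q}\Big).
\end{equation}
\end{prop}

The scheme identifies the channel uses in a block with the points of a finite action. It uses decode-and-forward for the labels, repetition coding for the tables, and compute-and-forward for $F$ and $F'$.

\subsection{Upper Bound}

We bound a quantity that is at least as large as $C$. Let
\begin{equation}
C^*=\sup\ \frac1n\Big[I(U;Z^n)-I(U;W_1)-I(U;W_2)\Big].
\label{eq:cstar}
\end{equation}
The supremum is over all block lengths, message sizes and encoders, and over all finite-valued $U$ such that $(U,W_1,W_2)$ is independent of the channel randomness. Taking $U=W_1\oplus W_2$ and applying Fano's inequality gives $C\le C^*$.

\begin{thm}
\label{thm:ub}
There are constants $K,\gamma>0$, computable from the test and $\ell$, such that for every $\eta$,
\begin{equation}
C\le C^*\le R_0+\eta^2\Big(v+\frac{|\cK|}{q}+K\eta^\gamma\Big).
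\end{equation}
\end{thm}

The derivation has four steps.

\subsubsection{Independence of the Sum from Each Message}
A code of rate above $R_0$ must use $D$ almost perfectly. The labels $L_e$ are then nearly uniform. The delivered and the withheld table bits of sender 1 are each nearly uniform too, even given $U$.

\subsubsection{Penalty from Interference}
The loss in rate is at least the conditional entropy of the active interference bits. It is smallest when the delivered bits of $Q$ repeat the withheld bits of $P$. Since the $t_r$ are distinct, the two copies of a bit must have the same address. The two sums in~\eqref{eq:cost} make this smallest loss the same for all lists, so that only the payoff remains.

\subsubsection{Necessity of Repetition Coding}
For any code that nearly attains this loss, a Fourier argument assigns to almost every delivered bit of $Q$ one withheld bit of $P$.

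\subsubsection{Recovering a Finite Action}
Sender 1 does not know the lists, and the assignment is independent of them. This forces the lists to describe neighborhoods in a finite action, whose average payoff is at most $v$.

\subsection{Uncomputability of the Modulo-Sum Capacity}

The following is our main result.

\begin{thm}
\label{thm:main}
For two-user discrete memoryless multiple access channels with rational transition probabilities, the following hold.
\begin{enumerate}
\item[(a)] No algorithm, given a channel, outputs a number within one bit of $C$.
\item[(b)] No algorithm, given a channel, enumerates rational upper bounds on $C$ whose infimum is at most $C+1$.
\item[(c)] No computable function of the channel and of a rational $\delta>0$ bounds the length of the shortest code with rate at least $C-\delta$ and error probability at most $\delta$.
\end{enumerate}
\end{thm}

By (a), every expression that can be evaluated numerically misses $C$ by at least one bit on some channel. This covers maxima and minima of mutual information expressions over auxiliary variables with computably bounded alphabets, and their extensions to any computable number of letters. It does not cover descriptions with unbounded auxiliary variables, such as those in~\cite{lifo}. By (b), no sound proof system with mechanically checkable proofs yields tight converses for all channels.

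\subsection{Two-Way Relaying}

A relay is not obliged to decode the sum. In the two-phase two-way relay channel the senders first use the MAC $n$ times, as above. The relay then maps $Z^n$ in an arbitrary way to $nB$ bits, which both senders receive without noise. Each sender must recover the message of the other. The {\em exchange capacity} $C_{\rm ex}(B)$ is the supremum of the achievable common rates.

\begin{thm}
\label{thm:relay}
No algorithm, given a channel and a rational $B$, outputs a number within one bit of $C_{\rm ex}(B)$.
\end{thm}

\section{Lower Bound: Proof of Prop.~\ref{prop:lb}}

Fix an action on $[n_0]$ and divide the $n$ channel uses into blocks of length $n_0$. Each message is split into three parts. The first two are sent block by block.

\subsection{Labels and Tables}

The first part has $\ell$ bits per use. Sender 1 transmits these bits as $O(i)$. Sender 2 regards its bits as labels $N(i)$ and transmits the lists $L_a(i)=N(ia)$. The receiver observes $O(i)$ and $L_e(i)=N(i)$. It thus obtains their sum, and it also learns every list.

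The second part has $M$ bits per use, which are placed in $P(i)$ and $P'(i)$. The other tables repeat them: for $r=(a,b,\alpha,\beta)$ we set
\[
Q_r(j)=P_r(ja),\qquad Q'_r(j)=P'_r(ja).
\]
The lists satisfy
\begin{equation}
\psi_{a,b}(L(j))=(a,b,N(ja),N(jab))=\phi_{a,b}(L(ja)).
\label{eq:match}
\end{equation}
Hence the bit of $P(i)\oplus P'(i)$ withheld at address $\phi_{a,b}(L(i))$ is delivered in use $ia^{-1}$. The receiver recovers all of $P\oplus P'$.

\subsection{Compute and Forward on the Noisy Part}

The receiver subtracts the known list bits from $\hat F$. The remaining interference lies in a subspace that the receiver knows, with one dimension for each distinct unknown bit that is active. By~\eqref{eq:match}, a withheld bit $P_r(i)$ occurs in exactly two coordinates of the interference. At least one of them is active with probability $t_r+\eta t_r-\eta t_r^2$. Also by~\eqref{eq:match}, this is exactly the amount that the two occurrences subtract in~\eqref{eq:cost}. After adding the noise bits, the expected dimension in one block is therefore
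\[
\frac{n_0}{4}-\eta^2\sum_{i=1}^{n_0}\E\,\bar p(L(i)).
\]

Both senders encode their third part, of $k'$ bits, into $F$ and $F'$ with the same uniformly random $k'\times mn$ binary matrix. If the subspace has total dimension $d$, the probability that some nonzero message is mapped into it is at most $2^{k'+d-mn}$. Outside this event the sum is recovered. The blocks contribute independently to $d$, so by the law of large numbers some fixed matrices achieve every total rate below
\[
R_0+\frac{\eta^2}{n_0}\sum_{i=1}^{n_0}\E\,\bar p(L(i)).
\]
The sets $\{a\in\cK:N(ia)=N(i)\}$ and $\{a\in\cK:ia=i\}$ differ with probability at most $|\cK|/q$. Taking the supremum over actions completes the proof.

\section{Upper Bound: Proof of Theorem~\ref{thm:ub}}
\label{sec:ub}

In this section the constants in $O(\cdot)$ are computable from the test and $\ell$. We write $o(1)$ for a quantity that is $O(\eta^\gamma)$ for some computable $\gamma>0$. None of these bounds depends on $n$ or on the code.

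\subsection{Preliminaries}

Let $\beta$ be a family of bits whose index set is determined by $\Omega$. Its {\em deficiency} is
\[
\df(\beta|\Omega)=\E[\text{number of bits in }\beta]-H(\beta|\Omega).
\]
It is non-negative, and it does not increase when we pass to a subfamily.

The first lemma is a standard form of Shearer's inequality~\cite{shearer}.

\begin{lemma}
\label{lem:sample}
Let $(\beta_u)$ be a finite family of random variables. Let $\cR$ be an independent random set of indices with $\Pr(u\in\cR)=p_u$. Then
\[
H(\beta_{\cR}|\cR)\ge\int_0^1H(\beta_{\{u:\,p_u>x\}})\,dx .
\]
\end{lemma}

\begin{proof}
Order the indices by decreasing $p_u$. By the chain rule, and since conditioning reduces entropy, the left side is at least $\sum_up_uH(\beta_u|\beta_{<u})$. This equals the right side.
\end{proof}

We will apply it for each value of a conditioning variable. The second lemma shows that the senders cannot pre-cancel the interference. It is a coordinatewise form of the state interchange argument in~\cite{khn}.

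\begin{lemma}
\label{lem:cancel}
Let $A,V$ be binary vectors. Let the bits of $S$ be independent of each other and of $(A,V,\Omega)$, with $p_u=\Pr(S_u=1)\le1/2$. Then $H(A\oplus SV|S,\Omega)\ge H(SV|S,\Omega)$.
\end{lemma}

\begin{proof}
Replace $A_u\oplus S_uV_u$ by $S_uV_u$, one coordinate at a time. Let $\Omega'$ consist of $\Omega$, the other state bits, and the other coordinates in their current form. Then $S_u$ is independent of $(A_u,V_u,\Omega')$, and
\[
(1-p_u)H(A_u|\Omega')+p_uH(A_u\oplus V_u|\Omega')\ge p_uH(V_u|\Omega').
\]
So no replacement increases the entropy.
\end{proof}

We also use Marton's coupling inequality~\cite{marton}. If the law of a sequence of length $n$ has relative entropy at most $xn$ with respect to a product law, then the two laws can be coupled so that the expected number of differing positions is at most $n\sqrt x$.

The last lemma says that repetition coding is necessary. It is proved in Section~\ref{sec:rep}.

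\begin{lemma}
\label{lem:rep}
Let $0<t\le1/4$. Let $P,Q\in\F_2^n$ and $\Omega$ be finite-valued random variables, and let $(\cI,\cJ)$ be a pair of random subsets of $[n]$, independent of $(P,Q,\Omega)$. Let $\cR$ contain each index with probability $t$, independently of the other indices and of all these variables. Suppose that
\begin{align}
\df(P|\Omega)&\le\delta n,\label{eq:h1}\\
\df(Q_{\cJ}|\Omega,\cJ)&\le\delta n,\label{eq:h2}\\
\E\sum_{j\in\cJ}H(Q_j|P_{\cR\cap\cI},\Omega)&\le(1-t)\E|\cJ|+\delta n,\label{eq:h3}
\end{align}
where the entropies in~\eqref{eq:h3} are evaluated for fixed sets. Then there is a random map $\pi:[n]\to[n]$, determined by $(P,Q,\Omega)$ and not depending on $\delta$, such that
\[
\E\,\big|\{j\in\cJ:\pi(j)\notin\cI\setminus\cE\}\big|\le K'\delta^{\gamma'}n
\]
for every random set $\cE$ with $\E|\cE|\le\delta n$. The set $\cE$ may depend arbitrarily on the other variables. The constants $K',\gamma'>0$ are computable from $t$.
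\end{lemma}

\subsection{Independence of the Sum from Each Message}

Fix a code and a variable $U$ as in~\eqref{eq:cstar}. From now on $O,P,Q,L,D,S,V$ denote entire sequences of length $n$. A {\em cell} is a pair $(i,r)$ of a channel use and an address. The withheld cells of $P$ and the delivered cells of $Q$ form the sets
\[
\cI=\{(i,r):r\in\Phi(L(i))\},\qquad \cJ=\{(i,r):r\in\Psi(L(i))\}.
\]
Both have size $gn$ and are independent of $W_1$. Put $\kappa=I(U;W_1)+I(U;W_2)$, $G=(U,D,L)$ and
\[
\Delta_0=(\ell+M)n-I(U;D)+\kappa,\qquad \Delta_1=H(L|U,D),\qquad \Delta=\Delta_0+\Delta_1 .
\]

Given $W_2$, the output $D$ is a function of $(O,P_{\cI^c},Q_{\cJ})$. Hence $I(U;D)\le\kappa+\ell n+H(P_{\cI^c},Q_{\cJ}|O,L)$, that is,
\begin{equation}
\df(P_{\cI^c},Q_{\cJ}|O,L)\le\Delta_0 .
\label{eq:delivered}
\end{equation}
In particular $\Delta_0\ge0$. Next,
\[
I(U;D)\le I(U;O)+H(L_e)+Mn-H(D|U,O),
\]
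and $\kappa-I(U;O)\ge I(U;W_1|O)$. Therefore
\begin{equation}
\df(L_e)+H(D|U,O)+I(U;W_1|O)\le\Delta_0 .
\label{eq:labels}
\end{equation}
Since $G$ contains $O$ and $L$, it follows that
\begin{equation}
I(W_1;G|O,L)\le I(W_1;G|O)\le I(W_1;U|O)+H(D|U,O)+H(L|U,D)\le\Delta .
\label{eq:leak}
\end{equation}
Thus, in any conditional entropy of functions of $(W_1,L)$, replacing the condition $(O,L)$ by $G$ changes the value by at most $\Delta$.

We now show that the withheld bits are nearly uniform as well. We couple $L$ with a copy $\tilde L$ of the same law so that $L_e(i)$ and $\tilde L_e(i)$ rarely agree. Generate the two label sequences one position at a time, each from its conditional law given its own past. If neither conditional law has an atom above $1/2$, the max-flow min-cut theorem gives a coupling under which the labels differ. A law with an atom above $1/2$ has entropy at most $1+\ell/2\le\ell-1$. In each sequence the expected number of such steps is thus at most $\df(L_e)\le\Delta_0$. Complete both label sequences to lists using the conditional law of $L$ given $L_e$.

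Every address in $\Phi(\lambda)$ records $\lambda_e$, so the corresponding sets satisfy $\E|\cI\cap\tilde\cI|\le2g\Delta_0$. For any fixed values of the two sets,
\[
\df(P_{\cI}|O)\le\df(P_{\tilde\cI^c}|O)+|\cI\cap\tilde\cI| .
\]
Averaging and using~\eqref{eq:delivered} gives $\df(P_{\cI}|O,L)\le(2g+1)\Delta_0$. Together with~\eqref{eq:delivered} and~\eqref{eq:leak}, this yields
\begin{equation}
\df(P_{\cI}|G)\le d,\qquad\df(Q_{\cJ}|G)\le d,\qquad\text{where } d=(2g+2)\Delta .
\label{eq:d}
\end{equation}
By the choice of $\tau$, we have $\tau Md=\Delta/12$.

\subsection{Penalty from Interference}

The state $S$ is independent of $(U,W_1,W_2)$. All entropies below are also conditioned on $S$, which we suppress. Let $\cA\subseteq\cI$ and $\cB\subseteq\cJ$ be the cells whose interference bits are active. Lemma~\ref{lem:cancel} gives
\begin{equation}
I(U;Z^n)\le I(U;D)+mn-H(SV|U,D).
\label{eq:start}
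\end{equation}
By Lemma~\ref{lem:sample}, the active list bits contribute at least $\Delta_1/2$ to the last entropy. Conditioning the other bits on all of $L$, and using the independence of the noise, we get
\begin{equation}
H(SV|U,D)\ge\frac{\Delta_1}{2}+H(P_{\cA}|G)+H(Q_{\cB}|P_{\cA},G)+\sum_i\E\,c(L(i)).
\end{equation}
By~\eqref{eq:cost}, the last sum equals $n/4-\E|\cA|-\eta\Lambda-\eta^2\Pi$, where
\[
\Pi=\sum_i\E\,\bar p(L(i)),\qquad
\Lambda=\E\bigg[\sum_{(i,r)\in\cJ}\Big(t_r-\frac{t_r^2}{2}\Big)-\sum_{(i,r)\in\cI}\frac{t_r^2}{2}\bigg].
\]
Substituting into~\eqref{eq:start} gives
\begin{equation}
I(U;Z^n)-\kappa\le nR_0+\eta^2\Pi-\frac\Delta2+\df(P_{\cA}|G)+\eta\Lambda-H(Q_{\cB}|P_{\cA},G).
\label{eq:mid}
\end{equation}

Let $\cI_{\ge r}$ and $\cJ_{\ge r}$ consist of the cells of $\cI$ and $\cJ$ with address at least $r$. Then $\E|\cA|=\tau\sum_r\E|\cI_{\ge r}|$. Lemma~\ref{lem:sample} and~\eqref{eq:d} give
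\begin{equation}
H(P_{\cA}|G)\ge\tau\sum_rH(P_{\cI_{\ge r}}|G)\ge\E|\cA|-\frac{\Delta}{12}.
\label{eq:first}
\end{equation}
In the same way, for each $r'$,
\begin{align*}
H(Q_{\cJ_{\ge r'}}|P_{\cA},G)
&\ge H(Q_{\cJ_{\ge r'}}|G)+H(P_{\cA}|Q_{\cJ_{\ge r'}},G)-\E|\cA|\\
&\ge\E|\cJ_{\ge r'}|-2d-\tau\sum_rI(P_{\cI_{\ge r}};Q_{\cJ_{\ge r'}}|G).
\end{align*}
We bound the mutual information by $\E|\cI_{\ge r}|$ if $r>r'$, and by $\E|\cJ_{\ge r'}|$ if $r<r'$. For $r=r'$ it is at most $\frac12(\E|\cI_{\ge r}|+\E|\cJ_{\ge r}|-d_r)$, where
\[
d_r=H(P_{\cI_{\ge r}}|Q_{\cJ_{\ge r}},G)+H(Q_{\cJ_{\ge r}}|P_{\cI_{\ge r}},G).
\]
When these bounds are summed over $r$ and $r'$, a cell with address $u$ receives the weight $\sum_{r\le u}(r-\frac12)=u^2/2$. One more application of Lemma~\ref{lem:sample} therefore yields
\begin{equation}
H(Q_{\cB}|P_{\cA},G)\ge\eta\tau\sum_{r'}H(Q_{\cJ_{\ge r'}}|P_{\cA},G)
\ge\eta\Lambda-\frac\Delta6+\frac{\eta\tau^2}{2}\sum_rd_r .
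\label{eq:second}
\end{equation}
Define $\Gamma=H(Q_{\cB}|P_{\cA},G)-\eta\Lambda+\Delta/6$, which is non-negative by~\eqref{eq:second}. Combining~\eqref{eq:mid} and~\eqref{eq:first}, we arrive at
\begin{equation}
I(U;Z^n)-\kappa\le nR_0+\eta^2\Pi-\frac\Delta4-\Gamma .
\label{eq:master}
\end{equation}

If the left side is at most $nR_0$, there is nothing to prove. Otherwise, since $\Pi\le n$,
\begin{equation}
\Delta\le4\eta^2n,\qquad H(Q_{\cB}|P_{\cA},G)\le\eta\Lambda+\eta^2n,\qquad d_r=O(\eta)n\ \text{ for all } r.
\label{eq:tight}
\end{equation}
By~\eqref{eq:master}, it remains to deduce from~\eqref{eq:tight} that
\begin{equation}
\Pi\le\Big(v+\frac{|\cK|}{q}+o(1)\Big)n .
\label{eq:goal}
\end{equation}

\subsection{Necessity of Repetition Coding}

We verify the hypotheses of Lemma~\ref{lem:rep} at each address $r$. Let $P^r,Q^r\in\F_2^n$ be the table entries at this address. Let $\cI_r=\{i:(i,r)\in\cI\}$, and define $\cJ_r$ and $\cA_r$ likewise. Let $\cB_0$ be the set of all cells, delivered or not, whose state bit for $Q$ is $1$. Thus $\cB=\cB_0\cap\cJ$ and $\E|\cB_0|=O(\eta)n$. Put
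\[
\Omega_r=\big(O,\ (P^u)_{u\ne r},\ \cB_0,\ Q_{\cB_0}\big).
\]
The triple $(P^r,Q^r,\Omega_r)$ is independent of $L$. The set $\cA_r$ is the intersection of $\cI_r$ with an independent set that contains each index with probability $t_r$.

By~\eqref{eq:leak} and~\eqref{eq:tight},
\begin{equation}
H(P_{\cI_{\ge r}}|Q_{\cJ_{\ge r}},O,L)+H(Q_{\cJ_{\ge r}}|P_{\cI_{\ge r}},O,L)=O(\eta)n .
\label{eq:flags}
\end{equation}
By~\eqref{eq:d}, the numbers $\E|\cI_{\ge r}|$ and $\E|\cJ_{\ge r}|$ differ by at most $d+d_r$. Consequently
\begin{equation}
\E|\cI_r|=\E|\cJ_r|+O(\eta)n,\qquad \Lambda=\sum_rt_r(1-t_r)\E|\cJ_r|+O(\eta)n .
\label{eq:sizes}
\end{equation}

First, \eqref{eq:delivered} and~\eqref{eq:flags} with $r=1$ give
\[
H(P|O)=H(P|O,L)\ge H(P_{\cI^c},Q_{\cJ}|O,L)-H(Q_{\cJ}|P_{\cI},O,L)\ge Mn-O(\eta)n .
\]
Revealing $Q_{\cB_0}$ costs at most $\E|\cB_0|$ bits. Hence $\df(P^r|\Omega_r)=O(\eta)n$, which is~\eqref{eq:h1}.

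Second, $(\Omega_r,L)$ determines $P_{\cI_{\ge r+1}}$. Applying~\eqref{eq:flags} at $r+1$ (if $r<M$) and then at $r$ gives $H(P^r_{\cI_r}|Q^r_{\cJ_r},\Omega_r,L)=O(\eta)n$. Thus
\begin{equation}
H(Q^r_{\cJ_r}|\Omega_r,L)\ge H(P^r_{\cI_r}|\Omega_r,L)-O(\eta)n\ge\E|\cJ_r|-O(\eta)n,
\label{eq:quniform}
\end{equation}
which is~\eqref{eq:h2}.

Third, let $h_r=\E\sum_{j\in\cJ_r}H(Q^r_j|P^r_{\cA_r},\Omega_r)$, with the entropies evaluated for fixed $\cA_r$. By subadditivity, \eqref{eq:quniform} and~\eqref{eq:sizes},
\begin{equation}
h_r\ge H(Q^r_{\cJ_r}|\Omega_r,L)-t_r\E|\cI_r|\ge(1-t_r)\E|\cJ_r|-O(\eta)n .
\label{eq:hlow}
\end{equation}
For the opposite direction, expand $H(Q_{\cB}|P_{\cA},O,L)$ by the chain rule. In the term of a cell $u=(j,r)$, enlarge the condition to include $Q_{\cB_0\setminus\{u\}}$. The event $u\in\cB_0$ has probability $\eta t_r$ and is independent of the messages and of all other state bits. Averaging over this event, and then enlarging the condition to include $\Omega_r$, we get
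\[
H(Q_{\cB}|P_{\cA},O,L)\ge\eta\sum_rt_rh_r .
\]
By~\eqref{eq:leak} and~\eqref{eq:tight}, the left side is at most $\eta\Lambda+5\eta^2n$. With~\eqref{eq:sizes} this gives
\[
\sum_rt_r\big(h_r-(1-t_r)\E|\cJ_r|\big)\le O(\eta)n .
\]
By~\eqref{eq:hlow} each term is at least $-O(\eta)n$, so each term is also at most $O(\eta)n$. This is~\eqref{eq:h3}.

Lemma~\ref{lem:rep} now provides maps $\pi_r:[n]\to[n]$. The collection $\pi=(\pi_r)$ is a function of $(W_1,\cB_0)$, and it is therefore independent of $L$.

\subsection{Recovering a Finite Action}

We say that a random statement holds for {\em almost all} $j$ if the expected number of exceptions is $o(1)n$. For $(a,b)\in\cG$, call $\pi_r(j)$ with $r=\psi_{a,b}(L(j))$ the $(a,b)$-{\em partner} of $j$. Note that $j\in\cJ_r$ for this $r$. We apply Lemma~\ref{lem:rep} with $\delta=o(1)$ and sum over the $M$ addresses. This gives two facts.
\begin{enumerate}
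\item[(i)] For almost all $j$, the $(a,b)$-partner $i$ satisfies $L_e(i)=L_a(j)$ and $L_b(i)=L_{ab}(j)$.
\item[(ii)] A statement that holds for almost all $i$ holds at the $(a,b)$-partner of almost all $j$. To see this, let $\cE$ be its set of exceptions.
\end{enumerate}
By~\eqref{eq:labels} and Marton's inequality, we can couple $L$ with independent uniform labels $N(1),\ldots,N(n)$ such that $L_e(i)=N(i)$ for almost all $i$. We take $(L,N)$ independent of $\pi$.

Consider first $b=e$, and write $r(\alpha)=(a,e,\alpha,\alpha)$. By (i) and (ii), for almost all $j$ the label $\alpha=L_a(j)$ solves
\begin{equation}
N(\pi_{r(\alpha)}(j))=\alpha .
\label{eq:coarse}
\end{equation}
Condition on $\pi$, and suppose that the positions $\pi_{r(\alpha)}(j)$, $\alpha\in\cL$, are not all equal. Then each of them corresponds to a proper subset of the values $\alpha$, and so~\eqref{eq:coarse} has no solution with probability at least $q^{-q}$. Since $q$ is fixed, these positions coincide for almost all $j$. Setting $\sigma_a=\pi_{r(0)}$, we conclude that
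\begin{equation}
L_a(j)=N(\sigma_aj)\quad\text{for almost all } j .
\label{eq:lists}
\end{equation}
In particular $N(j)=N(\sigma_ej)$ for almost all $j$. Distinct positions have equal labels with probability $1/q$, so $\sigma_ej=j$ for almost all $j$.

Now take any $(a,b)\in\cG$. Let $i=\pi_r(j)$ with $r=(a,b,N(\sigma_aj),N(\sigma_{ab}j))$. By~\eqref{eq:lists}, this is the partner of $j$ for almost all $j$. By (i), (ii) and~\eqref{eq:lists},
\begin{equation}
N(i)=N(\sigma_aj),\qquad N(\sigma_bi)=N(\sigma_{ab}j)\quad\text{for almost all } j .
\label{eq:fine}
\end{equation}
Condition on $\pi$ and on the labels of $\sigma_aj$ and $\sigma_{ab}j$. This fixes $i$ and $\sigma_bi$, while the labels of all other positions remain uniform. If $i$ or $\sigma_bi$ lies outside $\{\sigma_aj,\sigma_{ab}j\}$, then~\eqref{eq:fine} fails with conditional probability at least $1/2$. Hence, for almost all $j$, both lie in this set and~\eqref{eq:fine} holds.

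For such $j$ we have $i=\sigma_aj$ and $\sigma_bi=\sigma_{ab}j$, unless $\sigma_aj$ and $\sigma_{ab}j$ are distinct and carry the same label. Given $\pi$, the latter event has probability at most $1/q$. Whether $\sigma_b\sigma_aj$ equals $\sigma_{ab}j$ depends only on $\pi$. It follows that
\begin{equation}
\sigma_b\sigma_aj=\sigma_{ab}j\quad\text{for almost all } j .
\label{eq:hom}
\end{equation}

For a generator $s$, \eqref{eq:hom} shows that $\sigma_{s^{-1}}\sigma_sj=j$ for almost all $j$. The map $\sigma_s$ is injective on the set of these $j$. Extend this restriction to a permutation $j\mapsto js$ of $[n]$. Its inverse agrees with $\sigma_{s^{-1}}$ on the image of the set, and hence for almost all $j$. We have thus defined a finite action that depends only on $\pi$. Induction along the prefixes of a word, using~\eqref{eq:hom}, gives $\sigma_aj=ja$ for every $a\in\cK$ and almost all $j$.

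By~\eqref{eq:lists}, $L(j)=(N(ja))_{a\in\cK}$ for almost all $j$. The labels $N$ are independent of the action, so the sets $\{a\in\cK:N(ja)=N(j)\}$ and $\{a\in\cK:ja=j\}$ differ with probability at most $|\cK|/q$. By~\eqref{eq:value}, every realization of the action has average payoff at most $v$. This proves~\eqref{eq:goal}, and with it Theorem~\ref{thm:ub}.

\section{Repetition Coding: Proof of Lemma~\ref{lem:rep}}
\label{sec:rep}

The law of $P$ is only close to a product law, but the law of $\cR$ is exactly a product law. We therefore fix the realization of $(P,Q,\Omega)$ and carry out Fourier analysis in the variable $\cR$. The spectral step follows the method used for intersecting families by Friedgut~\cite{friedgut}. The last step proves a simple case of the Friedgut--Kalai--Naor phenomenon~\cite{fkn}.

In this section $o(1)$ denotes a quantity bounded by a constant times a positive power of $\delta$, both computable from $t$. We may assume that $\delta$ is below a computable threshold, and that $\cR$ is independent of $\cE$ as well. We regard $Q_j$ as taking the values $\pm1$. For a set $\cT\subseteq[n]$ put
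\[
a_j(\cT)=\E[Q_j|P_{\cT},\Omega],\qquad f_j(\cT)=Q_ja_j(\cT)\in[-1,1].
\]
For fixed $(P,Q,\Omega)$, expand $f_j(\cR)$ in the orthonormal basis formed by the products of the functions $(\one[i\in\cR]-t)/\sqrt{t(1-t)}$. Denote the coefficients by $\hat f_j(\cT)$, and let $\mu_j=\hat f_j(\emptyset)$. We define $\pi(j)$ as the first index $i$ that maximizes $|\hat f_j(\{i\})|$.

Write $\av{\cdot}=\frac1n\E\sum_{j\in\cJ}(\cdot)$, and omit the subscript $j$ inside the brackets. This is integration against a measure of total mass $\theta=\E|\cJ|/n\le1$. When no set is shown, the argument is $\cR$. By the definition of $a_j$,
\begin{equation}
\av{f}=\av{f^2}=\av{a^2}=:s,\qquad \av{f^3}=\av{a^4}.
\label{eq:moments}
\end{equation}
The function $\zeta(x)=1-h(\frac{1+x}{2})$ is a power series in $x^2$ with non-negative coefficients that sum to $1$. Its first term is $x^2/(2\ln2)$. Hence, on $[-1,1]$,
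\begin{equation}
\tfrac12x^2\le\zeta(x)\le\tfrac34x^2+\tfrac14x^4\le x^2 .
\label{eq:zeta}
\end{equation}
Hypothesis~\eqref{eq:h3} and the fact that conditioning reduces entropy give
\begin{equation}
s\ge\av{\zeta(a)}\ge\av{\zeta(a(\cR\cap\cI))}\ge t\theta-\delta .
\label{eq:info}
\end{equation}

\subsection{Nearly Disjoint Observations}

Let $\cR'$ be disjoint from $\cR$ and have the same law. Precisely, each index independently joins $\cR$, joins $\cR'$, or joins neither, with probabilities $t$, $t$ and $1-2t$. Put $\cR''=(\cR\cap\cE)\cup(\cR'\setminus\cE)$. We claim that
\begin{equation}
\av{f(\cR)f(\cR'')}=\av{a(\cR)a(\cR'')}\le\sqrt{6\delta+2h(\delta)}=o(1).
\label{eq:corr}
\end{equation}

In proving the claim we condition throughout on $(\cI,\cJ,\cR,\cR')$. Draw $\tilde Q$ from the conditional law of $Q$ given $(P_{\cR},\Omega)$, using fresh randomness. Then $(\tilde Q,\Omega)$ has the law of $(Q,\Omega)$, and $\av{a(\cR)a(\cR'')}=\av{\tilde Q\,a(\cR'')}$. Each $a_j(\cR'')$ is a function of $\Theta=(\Omega,\cE,P_{\cE},P_{\cR'})$. By data processing,
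\[
I(\tilde Q;\Theta|\Omega)\le I(P_{\cR};P_{\cR'}|\Omega)+H(\cE)+\E|\cE|\le(2\delta+h(\delta))n .
\]
Here we used~\eqref{eq:h1} and the disjointness of $\cR$ and $\cR'$. Together with~\eqref{eq:h2}, this gives $\df(\tilde Q_{\cJ}|\Theta)\le(3\delta+h(\delta))n$. By subadditivity of entropy and~\eqref{eq:zeta},
\[
\av{\E[\tilde Q|\Theta]^2}\le6\delta+2h(\delta).
\]
The claim follows from the Cauchy--Schwarz inequality.

\subsection{Concentration on the First Fourier Level}

Let $\rho=t/(1-t)\le1/3$. Given $\cE$, the pair $(\cR,\cR'')$ has independent coordinates. Their correlation is $1$ on $\cE$ and $-\rho$ elsewhere. Thus, by Parseval's identity and~\eqref{eq:corr},
\[
\av{\sum_{\cT}\hat f(\cT)^2\big(\rho+(-\rho)^{|\cT\setminus\cE|}\big)}\le\rho s+o(1).
\]
The weight is $1+\rho$ if $\cT\subseteq\cE$, zero if $|\cT\setminus\cE|=1$, and at least $\rho/2$ otherwise. Divide by $1+\rho$, noting that $\rho/(1+\rho)=t$. Since $\av{\mu}=s$, we have $\av{\mu^2}-ts=\av{(\mu-t)^2}+t(s-t\theta)$. We obtain
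\begin{equation}
\av{(\mu-t)^2}+t(s-t\theta)+\av{\sum_{i\in\cE}\hat f(\{i\})^2}
+\frac t2\av{\sum_{|\cT\setminus\cE|\ge2}\hat f(\cT)^2}\le o(1).
\label{eq:spectral}
\end{equation}
By~\eqref{eq:info}, the second term is at least $-t\delta$. So each of the four terms is $o(1)$. The same inequality holds with the empty set in place of $\cE$.

\subsection{One Dominant Coefficient}

By~\eqref{eq:moments}--\eqref{eq:info} and $s=t\theta+o(1)$,
\[
\av{(f-f^2)^2}\le2\av{f^2(1-f)}=2\av{a^2-a^4}\le8\big(s-\av{\zeta(a)}\big)=o(1).
\]
Write the first-level part of $f_j$ as
\[
f_j^{(1)}=\sum_i\beta_i(\one[i\in\cR]-t),\qquad\beta_i=\frac{\hat f_j(\{i\})}{\sqrt{t(1-t)}} .
\]
Apply Markov's inequality to the preceding bound and to~\eqref{eq:spectral} for the empty set. Outside a set of measure $o(1)$ of indices $j$ and realizations,
\[
\mu_j=t+o(1),\qquad\E_{\cR}|f_j-f_j^2|=o(1),\qquad\E_{\cR}\big(f_j-t-f_j^{(1)}\big)^2=o(1).
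\]
Fix such an index and realization. The first three moments of $f_j$ are all $t+o(1)$. Hence the second and third moments of $f_j-t$ are $t(1-t)+o(1)$ and $t(1-t)(1-2t)+o(1)$.

Expanding the fourth power and using $\sum_i\hat f_j(\{i\})^2\le1$ shows that $\E_{\cR}(f_j^{(1)})^4\le3+1/t$. By the Cauchy--Schwarz inequality, $f_j^{(1)}$ therefore has the same second and third moments as $f_j-t$, up to $o(1)$. These moments equal $t(1-t)\sum_i\beta_i^2$ and $t(1-t)(1-2t)\sum_i\beta_i^3$. Thus
\[
|\beta_{\pi(j)}|=\max_i|\beta_i|\ge\frac{\sum_i\beta_i^3}{\sum_i\beta_i^2}=1-o(1).
\]
We conclude that $\hat f_j(\{\pi(j)\})^2\ge t/2$ outside a set of measure $o(1)$.

It remains to locate $\pi(j)$. The function $f_j(\cR\cap\cI)$ does not depend on the coordinates outside $\cI$. Using Parseval's identity, the tower property, \eqref{eq:zeta} and~\eqref{eq:info},
\[
\av{\sum_{i\notin\cI}\hat f(\{i\})^2}\le\av{\big(a(\cR)-a(\cR\cap\cI)\big)^2}
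=s-\av{a(\cR\cap\cI)^2}=o(1).
\]
By~\eqref{eq:spectral}, the sum over $i\in\cE$ also has average $o(1)$. So the event $\pi(j)\notin\cI\setminus\cE$ has measure $o(1)$, as required.

\section{Uncomputability: Proof of Theorem~\ref{thm:main}}

Given a test and a rational $\varepsilon>0$, choose $\ell\ge4$ with $|\cK|/q\le\varepsilon/2$. Then choose a rational $\eta\in(0,1/4]$ with $K\eta^\gamma\le\varepsilon/2$. By Prop.~\ref{prop:lb} and Theorem~\ref{thm:ub}, we have computed a channel for which
\begin{equation}
R_0+\eta^2(v-\varepsilon)\le C\le C^*\le R_0+\eta^2(v+\varepsilon).
\label{eq:sandwich}
\end{equation}
Grouping $k$ uses of a channel into a single use multiplies $C$ by $k$. An accuracy of one bit on all channels therefore yields an accuracy of $1/k$ for every $k$.

An algorithm as in (a) would thus approximate $C$ to within $\eta^2\varepsilon$. By~\eqref{eq:sandwich} it would approximate $v$ to within $2\varepsilon$, contrary to Fact~\ref{fact}.

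An algorithm as in (b) would enumerate upper bounds on $C$ with infimum $C$. By~\eqref{eq:sandwich}, running it for a sequence $\varepsilon\to0$ would enumerate upper bounds on $v$ with infimum $v$. Listing the finite actions gives lower bounds with supremum $v$. Waiting until the two are close would again approximate $v$.

Finally suppose that a bound as in (c) exists. A code of length $n$ with error probability at most $\delta\le1/2$ has at most $n\log|\cZ|+1$ bits in each message. So a finite search finds the largest rate $R_\delta$ among the codes within the length bound whose error probability is at most $\delta$. We have $R_\delta\ge C-\delta$, while Fano's inequality gives $(1-\delta)R_\delta-h(\delta)\le C^*$. Since $R_\delta\le\log|\cZ|+1$, we can compute a $\delta$ for which $R_\delta$ is within $\eta^2\varepsilon$ of the interval $[C,C^*]$. By~\eqref{eq:sandwich} this too contradicts Fact~\ref{fact}.

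\section{Two-Way Relaying: Proof of Theorem~\ref{thm:relay}}

Take the channel in~\eqref{eq:sandwich}, and let $x=B-C_{\rm ex}(B)\ge0$. If $B\le C$, the relay can decode and broadcast the sum, so $x=0$. We show conversely that, whenever $x<1/4$,
\begin{equation}
B-C^*\le3x+h(\sqrt x)+\sqrt x\log|\cZ| .
\label{eq:relay}
\end{equation}

Fix $y\in(x,1/4)$, and let $U$ be the index sent by the relay. By Fano's inequality there is a code for which $I(U;W_2|W_1)$ and $I(U;W_1|W_2)$ are both at least $(B-y)n$. Now
\[
nB\ge H(U)=I(U;W_1)+I(U;W_2|W_1)+H(U|W_1,W_2),
\]
and the same holds with the senders interchanged. So each of $I(U;W_1)$, $I(U;W_2)$ and $H(U|W_1,W_2)$ is at most $yn$.

This $U$ depends on the channel randomness $\Xi=(S,\nu)^n$, so we cannot yet apply~\eqref{eq:cstar}. However,
\[
I(\Xi;U,W_1,W_2)=I(\Xi;U|W_1,W_2)\le yn .
\]
Apply Marton's inequality for each value of $(U,W_1,W_2)$, and then Jensen's inequality. We obtain a copy $\tilde\Xi$ of $\Xi$ that is independent of $(U,W_1,W_2)$ and differs from $\Xi$ in at most $n\sqrt y$ uses on average. Let $\tilde Z^n$ be the output produced by the same inputs and $\tilde\Xi$. Since $U$ is a function of $Z^n$, Fano's inequality applied to each use gives
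\[
H(U|\tilde Z^n)\le H(Z^n|\tilde Z^n)\le n\big(h(\sqrt y)+\sqrt y\log|\cZ|\big).
\]
Now~\eqref{eq:cstar} applies to $U$ and $\tilde Z^n$. As $H(U)\ge(B-y)n$, it gives
\[
C^*\ge B-3y-h(\sqrt y)-\sqrt y\log|\cZ| .
\]
Letting $y$ decrease to $x$ proves~\eqref{eq:relay}.

For a rational $u\in[0,1]$, set $B=R_0+\eta^2u$. If $v\ge u+\varepsilon$, then $B\le C$ and $x=0$. If $v\le u-2\varepsilon$, then $B-C^*\ge\eta^2\varepsilon$, and~\eqref{eq:relay} gives $x\ge x_0$ for a computable $x_0>0$. Grouping $k$ channel uses and replacing $B$ by $kB$ multiplies the exchange capacity by $k$. An algorithm with an accuracy of one bit could therefore distinguish the two cases. Running it for $u$ on a grid of spacing $\varepsilon$ would determine $v$ to within $4\varepsilon$, contrary to Fact~\ref{fact}.

\section{Conclusions}

Decoding both messages over a two-user multiple access channel has a single-letter solution, but the capacity for decoding only their modulo-two sum is uncomputable. The main ingredient is an upper bound which extracts a finite system of permutations from an arbitrary near-optimal code. It uses only that the decoded variable is nearly independent of each message. For this reason it also applies to two-phase two-way relaying with an unrestricted relay.

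Exact capacity theorems for the modulo-sum must therefore rely on special structure in the channel. Our construction needs growing alphabets, and it lets one input select which sums are observed. It would be interesting to know whether the capacity is computable for binary inputs, or for two-user channels that are linear in each state, as is the erasure model of~\cite{khn}.

\end{document}
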